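\documentclass[letterpaper,reqno,11pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[totalheight=9.4in,totalwidth=6.2in,centering]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\hP}{\widehat{\mathsf{P}}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\hJ}{\widehat J}
\newcommand{\fS}{\mathbf{S}}
\newcommand{\fH}{\mathbf{H}}
\newcommand{\fK}{\mathbf{K}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\LC}{\mathrm{LC}}
\newcommand{\p}{\partial}
\newcommand{\I}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\uno}[1]{\mathbf{1}_{#1}}
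\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Why KP governs random growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A randomly growing interface can be run backwards in two ways: by order duality, or by time reversal from Brownian equilibrium. We show that if the two agree, then the growth is integrable. For any spatially homogeneous and ergodic Markov kernel with this property, the minors of the Brownian scattering matrix evolve in mean by a flow of the Kadomtsev--Petviashvili (KP) hierarchy. If all slopes are allowed, positivity forces the flow to be cubic. As a consequence, the only such Markov processes are the KPZ fixed point, run at constant speed, and its translates. No scaling invariance, microscopic model, coupling of initial data or moment bound is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Integrability from two time reversals}

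The KPZ fixed point $\fh(t,x)$ is the Markov process which describes one dimensional random growth on large scales \cite{MQR}. Quastel and Remenik \cite{QR} discovered that its finite dimensional distributions obey the matrix KP equation. In particular, for any deterministic initial data, $\phi=\p_r^2\log\pp(\fh(t,x)\le r)$ solves
\begin{equation}\label{eq:KP}
\p_t\phi+\tfrac12\p_r\phi^2+\tfrac1{12}\p_r^3\phi+\tfrac14\p_r^{-1}\p_x^2\phi=0.
\end{equation}
Their proof differentiates a Fredholm determinant inherited from TASEP. They point out that it provides no physical explanation, and ask why the marginals should satisfy any closed equation \cite[Rem.~1.2]{QR}.

Since then, closed equations have been found for polynuclear growth \cite{MQR2} and for many other solvable models \cite{Rod}, and \eqref{eq:KP} has been shown to characterize the one point law \cite{QRo}. These results concern models which are given explicitly. They leave open which property of a growth process makes it integrable, and why, among the infinitely many flows of the KP hierarchy, the third one appears.

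We will derive both facts from a single symmetry. The derivation takes place in the continuum and concerns one Markov kernel, so it uses neither a generator nor a time parameter.

\subsection{Symmetric kernels}

Fix $c\in(0,\infty]$. Let $\UC_c$ be the set of upper semicontinuous $f\colon\rr\to[-\infty,\infty)$ such that $f\not\equiv-\infty$ and $f(x)\le A+2b|x|$ for some $A\in\rr$ and $b<c$. We give it the $\sigma$-field generated by suprema over compact sets, and put $\LC_c=-\UC_c$. The state space of the KPZ fixed point is $\UC=\UC_\infty$. For a closed set $D$, $f|_D$ denotes the function equal to $f$ on $D$ and to $-\infty$ elsewhere. A function in $\UC_c$ (respectively $\LC_c$) is \emph{compactly supported} if it equals $-\infty$ (respectively $+\infty$) outside a compact set.

All Brownian motions have diffusion coefficient $2$. For $p,q\in\rr$ let $W_{p,q}$ be the following $\sigma$-finite measure on continuous paths $B\colon\rr\to\rr$. The height $B(0)$ has density $e^{(q-p)u}$, and the increments are independent of it and Brownian, with drift $2p$ on $(-\infty,0]$ and $2q$ on $[0,\infty)$. Write $W=W_{0,0}$. On any interval $[x_1,x_2]$ we have
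\begin{equation}\label{eq:W}
dW_{p,q}=e^{qB(x_2)-q^2x_2}\,e^{-pB(x_1)+p^2x_1}\,dW.
\end{equation}
In particular, translating a set of paths by the vector $(x,r)$ multiplies its measure by $e^{(q-p)r-(q^2-p^2)x}$.

If $\sP$ is a Markov kernel on $\UC_c$, we write $\sP(f;\cdot)$ and $\ee_f$ for the law and expectation of the output $h$ when the input is $f$. The output of a kernel $\hP$ on $\LC_c$ will be called $k$.

\begin{defn}\label{def:sym}
A Markov kernel $\sP$ on $\UC_c$ is \emph{symmetric} if there is a Markov kernel $\hP$ on $\LC_c$ such that the following hold.
\begin{enumerate}[itemsep=2pt]
\item[(H)] \emph{Homogeneity.} $\sP$ commutes with the translations $f\mapsto f(\cdot-x)+r$.
\item[(D)] \emph{$\hP$ is the order dual.} $\sP(f;h\le g)=\hP(g;k\ge f)$ for all $f\in\UC_c$ and $g\in\LC_c$.
\item[(R)] \emph{$\hP$ is the time reversal.} $W(df)\,\sP(f;dg)=W(dg)\,\hP(g;df)$ as measures on $\LC_c\times\UC_c$.
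\item[(E)] \emph{Ergodicity.} If the input $f$ is a Brownian motion with drift $2p$, $|p|<c$, then the stationary process $x\mapsto(f(x+\cdot)-f(x),\,h(x+\cdot)-f(x))$ is ergodic. The same holds for $\hP$.
\end{enumerate}
\end{defn}

Condition (D) is duality in the sense of Siegmund \cite{Sie}. It holds for any dynamics given by a last passage problem. Condition (R), by itself, says little more than that Brownian motion is invariant. The content of the definition is that \emph{the same $\hP$ serves for both}. For the KPZ fixed point, $k=-\fh(t,\cdot\,;-g)$ and (D) is skew time reversibility; see Sec.~\ref{sec:ex}.

\subsection{Main results}

For $p\ne q$ define the \emph{scattering matrix} of a height function $f$ by
\begin{equation}\label{eq:S}
S_f(p,q)=\begin{cases}\phantom{-}W_{p,q}(B\not\ge f)&\text{if }p<q,\\ -W_{p,q}(B\ge f)&\text{if }p>q.\end{cases}
\end{equation}
The second quantity is always finite, while the first may be $+\infty$. For the narrow wedge at the origin, $S_f(p,q)=1/(q-p)$. In general $S_f$ is the Brownian scattering transform of \cite{MQR,QR} written in the basis of exponentials (see \eqref{eq:contour}). We also need the kernel which places a Brownian line above $f$,
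\[
\Lambda_{p,q}(f;dg)=\uno{g\ge f}\,W_{p,q}(dg).
\]
It is the transfer operator for ensembles of non-intersecting Brownian lines.

\begin{thm}\label{thm:int}
Let $\sP$ be a symmetric kernel on $\UC_c$. There is a function $\Theta\colon(-c,c)\to\rr$ with $\Theta(0)=0$ such that, for all $p,q\in(-c,c)$,
\begin{equation}\label{eq:comm}
\sP\,\Lambda_{p,q}=e^{\Theta(q)-\Theta(p)}\,\Lambda_{p,q}\,\sP .
\end{equation}
Moreover, for every $f\in\UC_c$, every $n\ge1$ and all $p_i,q_j\in(-c,c)$ with $\min_ip_i>\max_jq_j$,
\begin{equation}\label{eq:wick}
\ee_f\det\big[S_h(p_i,q_j)\big]_{i,j=1}^n=\det\big[e^{-\Theta(p_i)}S_f(p_i,q_j)\,e^{\Theta(q_j)}\big]_{i,j=1}^n.
\end{equation}
For $n=1$, \eqref{eq:wick} holds for all $p\ne q$.
\end{thm}

The identity \eqref{eq:wick} is the closure mechanism. The mean of $S_h$ evolves linearly, and \emph{the mean of a minor is the minor of the mean}. In Sato's theory \cite{MJD} the minors are Pl\"ucker coordinates, and conjugation by $e^{\Theta}$ is the general flow of the KP hierarchy. We call $\Theta$ the \emph{dispersion relation} of $\sP$. Translation by $(x,r)$ has $\Theta(z)=rz-xz^2$. For $c<\infty$ non-polynomial dispersion relations occur (Ex.~\ref{ex:queue}). If every slope is allowed, they do not.

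\begin{thm}\label{thm:cubic}
The dispersion relation of a symmetric kernel on $\UC$ has the form
\[
\Theta(z)=\tfrac13\kappa z^3-xz^2+rz\qquad\text{with }\kappa\ge0,\ x,r\in\rr .
\]
If $f$ is compactly supported, then $(q-p)S_h(p,q)$ extends almost surely to an entire function, and \eqref{eq:wick} holds for all complex $p_i,q_j$ with $p_i\neq q_j$.
\end{thm}

The three terms of $\Theta$ correspond to the three linear differential relations from which KP is obtained in \cite[Thm.~1.3]{QR}. Their degrees give the 1:2:3 scaling. The $1$ and the $2$ come from Brownian motion. The $3$ will come from the positivity of $\sP$.

Let $\sK_t$ be the transition kernel of the KPZ fixed point, with $\sK_0$ the identity.

\begin{thm}\label{thm:kpz}
A semigroup $(\sP_t)_{t>0}$ of Markov kernels on $\UC$ consists of symmetric kernels if and only if $\sP_t$ equals $\sK_{\kappa t}$ followed by translation by $(x(t),r(t))$, for a constant $\kappa\ge0$ and additive functions $x(\cdot),r(\cdot)$.
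\end{thm}

The functions $x(\cdot),r(\cdot)$ are linear as soon as $\sP_t$ is measurable in $t$. Together with \cite[Thm.~1.1]{QR}, the theorem says that a symmetric growth process is either a rigid translation or, in a moving frame and a suitable unit of time, is governed by KP for all initial data.

\begin{rem}\leavevmode
\begin{enumerate}[label=\arabic*.,itemsep=2pt]
\item The idea is short. Condition (D) intertwines $\sP$ and $\hP$ through the kernel $\uno{f\le g}$, and (R) intertwines them through $W$. Composing the two eliminates $\hP$ and leaves an operator commuting with $\sP$, namely $\Lambda_{0,0}$. This operator is degenerate, so the first task is to deform it to $\Lambda_{p,q}$. Products of the $\Lambda_{p,q}$ are determinants by the Karlin--McGregor formula.

\item The closest earlier work is \cite{MQR2}. There the linear evolution of the hitting kernel of polynuclear growth is traced to skew time reversibility, and the passage to determinants uses that each jump of the model is a rank one perturbation. Here there are no jumps to examine, and the determinants come from the symmetry as well. That duality and reversibility together produce a commuting operator is a known principle \cite{GKRV}. Siegmund duality is used to build interlacing diffusions in \cite{War,AOW}. The $W_{p,q}$ are continuum relatives of the shock measures of \cite{BS}, and the use of non-intersecting Brownian lines to identify a random function is due to Vir\'ag \cite{Vir}.

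\item Other characterizations start from different data. Aggarwal and Huang \cite{AH} characterize the Airy line ensemble by its Gibbs property and parabolic shape. Dauvergne and Zhang \cite{DZ} characterize the directed landscape given the KPZ fixed point. Gr\"afner, Gubinelli and Perkowski \cite{GGP} single out the stationary fixed point among weak solutions of Burgers' equation. Thm.~\ref{thm:kpz} prescribes no shape, marginal or equation. It is a variant of the conjecture in \cite{MQR} that the fixed point is determined by its symmetries, but not that conjecture itself: we assume (R), and in exchange the scaling is a conclusion.

\item Thms.~\ref{thm:int} and \ref{thm:cubic} use nothing about the KPZ fixed point. The proof of Thm.~\ref{thm:kpz} uses the formula of \cite{MQR} to recover a distribution from its minors. We expect that a single symmetric kernel on $\UC$ is already a translate of some $\sK_t$, but our proof of that last step needs the semigroup.
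\end{enumerate}
\end{rem}

\noindent{\bf Outline.}\enspace Sec.~\ref{sec:ex} gives examples, including the ``if'' part of Thm.~\ref{thm:kpz}. The three theorems are proved in Secs.~\ref{sec:comm}, \ref{sec:cubic} and \ref{sec:kp}. Appx.~\ref{app} contains two facts about the kernel of \cite{MQR}.

\section{Examples}\label{sec:ex}

\begin{ex}{\bf(KPZ fixed point)}\label{ex:kpz}\enspace
Let $\sP=\sK_t$, and let $\hP(g;\cdot)$ be the law of $-\fh(t,\cdot\,;-g)$. Then (H) and (D) are contained in \cite[Thm.~4.5]{MQR}. For (R), recall that reversing time in stationary TASEP at density $\frac12$ reverses the direction of the jumps, as does changing the sign of the height function. So if $f,g$ are the initial and final heights, the pairs $(f,g)$ and $(-g,-f)$ have the same law modulo a common vertical shift. This passes to the 1:2:3 limit by the convergence theorem of \cite{MQR}, and integrating over the shift gives (R).

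For (E) we use the representation $\fh(t,x;f)=\sup_y\{f(y)+\mathcal L(y,0;x,t)\}$ in terms of the directed landscape \cite{DOV,NQR}. The landscape is mixing under spatial shifts \cite[Appx.~B]{BSS}, and so are the increments of $f$. The process in (E) is a factor of their product, and the same applies to $\hP$.

Composing $\sP$ with a translation, and $\hP$ with its inverse, preserves all four conditions. This proves the ``if'' part of Thm.~\ref{thm:kpz}.
\end{ex}

\begin{ex}{\bf(Brownian queue)}\label{ex:queue}\enspace
Let $c<\infty$, let $X$ be a Brownian motion with drift $-2c$, and set
\[
h(x)=\sup_{y\le x}\{f(y)+X(x)-X(y)\},\qquad k(y)=\inf_{x\ge y}\{g(x)-X(x)+X(y)\}.
\]
Here (H), (D) and (E) are immediate, and (R) is the reversibility behind the Brownian Burke theorem \cite{OY}. Start from the narrow wedge at the origin. If $B$ is an independent Brownian motion with drift $2q$ and $B(0)=X(0)$, then $M=\sup_{x\ge0}(X-B)$ is exponential with rate $c+q$. Hence $(q-p)\,\ee S_h(p,q)=\ee e^{(q-p)M}=(c+q)/(c+p)$, and
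\[
\Theta(z)=\log(1+z/c).
\]
In the KP hierarchy this is a Miwa shift.
\end{ex}

\begin{ex}{\bf(Dropping a hypothesis)}\enspace
The Hopf--Lax semigroup $h(x)=\sup_y\{f(y)-(x-y)^2/t\}$ satisfies (H), (D) and (E), but not (R). The KPZ fixed point run along an independent Poisson process satisfies (H), (D) and (R). It is not of the form given in Thm.~\ref{thm:kpz}, so (E) cannot be omitted either.
\end{ex}

\section{Derivation of the commutation relation}\label{sec:comm}

In this section $\sP$ is a symmetric kernel on $\UC_c$, and $p,q\in(-c,c)$. The events $\{h\le\gamma\}$, with $\gamma\in\LC_c$ compactly supported, form a generating $\pi$-system, and similarly in $\LC_c$. So (D) determines $\hP$, which is therefore homogeneous too. It follows that Defn.~\ref{def:sym} is invariant under the reflection $x\mapsto-x$, and under the \emph{exchange} which changes the sign of all heights and swaps $\sP$ with $\hP$.

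\subsection{Locality}

Duality alone limits the influence of distant initial data. Note that, by (D), $\sP(f;h\le\gamma)$ is decreasing in $f$.

\begin{lem}\label{lem:loc}
Let $\gamma\in\LC_c$ be compactly supported.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If real valued $f,f'\in\UC_c$ agree outside a closed set $D\neq\emptyset$, then
\[
|\sP(f;h\le\gamma)-\sP(f';h\le\gamma)|\le\sP\big((f\vee f')|_D;h\not\le\gamma\big).
\]
\item If $A\in\rr$ and $0\le b<c$, then $\sP\big((A+2b|\cdot|)|_{\{|x|\ge R\}};h\not\le\gamma\big)\to0$ as $R\to\infty$.
\item If $f$ is real valued and $x\in\rr$, then $h(x)$ is almost surely finite.
\end{enumerate}
\end{lem}

\begin{proof}
Let $k$ have law $\hP(\gamma;\cdot)$. When $k\ge(f\vee f')|_D$, the conditions $k\ge f$ and $k\ge f'$ are equivalent. This gives (a).

For (b) take $b<b'<c$. Since $h$ is bounded above on compact sets,
\[
\pp(k\ge2b'|\cdot|-y)=\sP(2b'|\cdot|\,;h\le\gamma+y)\longrightarrow1\qquad\text{as }y\to\infty .
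\]
So $k(x)-2b|x|\to\infty$ almost surely as $|x|\to\infty$, and (b) follows from (D).

For (c) let $\gamma$ be $0$ at $x$ and $+\infty$ elsewhere. Then $\sP(f;h(x)\le-y)=\pp(k\ge f+y)$. This tends to $0$ as $y\to\infty$, because $k$ is finite somewhere.
\end{proof}

\subsection{Changing the slopes at infinity}

Define measures on $\LC_c\times\UC_c$ by
\[
J_{p,q}(df,dg)=W_{p,q}(df)\,\sP(f;dg),\qquad \hJ_{p,q}(df,dg)=W_{p,q}(dg)\,\hP(g;df).
\]
Condition (R) says that $J_{0,0}=\hJ_{0,0}$. By \eqref{eq:W}, a change of slope amounts to an exponential weight on a distant height. The next lemma shows that it makes no difference, up to a constant, whether this is the height of $f$ or of $g$.

\begin{lem}\label{lem:tilt}
For each $q$ there is $\lambda_+(q)\in(0,\infty)$ such that, for all $p$ and $\lambda>0$, the identity $J_{p,0}=\lambda\hJ_{p,0}$ implies $J_{p,q}=\lambda\,\lambda_+(q)\hJ_{p,q}$.
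\end{lem}

\begin{proof}
For $L>0$ let $dW^L=e^{qB(L)-q^2L}dW_{p,0}$. Under $W^L$ the height $B(0)$ has density $e^{(q-p)u}$, and the drifts on $(-\infty,0]$, $[0,L]$ and $[L,\infty)$ are $2p$, $2q$ and $0$. Define $J^L$ and $\hJ^L$ as above, with $W^L$ in place of $W_{p,q}$. If $\Delta_L=g(L)-f(L)$, the hypothesis gives
\begin{equation}\label{eq:JL}
e^{q\Delta_L}J^L=\lambda\hJ^L .
\end{equation}

Fix $m>0$ and compactly supported $\varphi\in\UC_c$, $\gamma\in\LC_c$ with $\varphi(0)\ge-m$ and $\gamma(0)\le m$. Let
\[
E=\{f\ge\varphi,\ f(0)<m\}\cap\{g\le\gamma,\ g(0)>-m\}.
\]
Let $\xi$ be the output of $\sP$ at the origin when the input is a Brownian motion through $(0,0)$, with drift $2q$ on the left and $0$ on the right. It is finite by Lem.~\ref{lem:loc}(c). We claim that for every $\chi\in C_c^1(\rr)$,
\begin{equation}\label{eq:claim}
\lim_{N\to\infty}\frac1N\int_0^NJ^L\big[\uno{E}\,\chi(\Delta_L)\big]\,dL=J_{p,q}(E)\,\ee\chi(\xi).
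\end{equation}
On $E$ we have $f(0)\in[-m,m)$. So it is enough to prove the claim conditionally on $f(0)$, and then we are dealing with probability measures. We may also take $L$ to the right of the support of $\varphi$.

We first record how Lem.~\ref{lem:loc} is used. Write $\chi(\Delta_L)=-\int\chi'(y)\uno{g(L)\le f(L)+y}\,dy$. Given $f$, the expectations of $\uno{E}\chi(\Delta_L)$, of $\chi(\Delta_L)$ and of $\chi(\Delta_L)\chi(\Delta_{L'})$ are then signed mixtures, of bounded total mass, of probabilities of the type in Lem.~\ref{lem:loc}(a). By a union bound, the error term there is at most a sum of terms each involving only a fixed compact set, or only the point $L$, or only the point $L'$. Now fix $b$ with $|p|\vee|q|<b<c$. Every input used below has all its drifts in $\{2p,2q,0\}$. So for each $x_0$ it satisfies $f(x)\le f(x_0)+A+2b|x-x_0|$, with a finite random $A$ whose law depends neither on $x_0$ nor on where the drift changes. Lem.~\ref{lem:loc}(b), (H) and dominated convergence therefore give the following.
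\begin{enumerate}
\item[$(*)$] Changing the drift of $f$ on a half line at distance at least $R$ from the observed points changes these conditional expectations by $o(1)$ in probability as $R\to\infty$, uniformly in $L,L'$.
\end{enumerate}

Apply $(*)$ to change the drift on $[L+R,\infty)$ from $0$ to $2q$. The new input has density $\rho_L=e^{-q(f(L+R)-f(L))+q^2R}$ with respect to $W_{p,q}$. Hence, up to an error which vanishes as $R\to\infty$ uniformly in $L$,
\[
J^L[\uno{E}\,\chi(\Delta_L)]\quad\text{equals}\quad J_{p,q}[\uno{E}Z_L],\qquad Z_L=\rho_L\,\chi(\Delta_L).
\]
Keep $R$ fixed. All moments of $\rho_L$ are bounded in $L$. Apply $(*)$ again, now changing the drift on $(-\infty,0]$ from $2p$ to $2q$. As $L\to\infty$, the means of $Z_L$ and $Z_LZ_{L+\ell}$ converge to their values under $J_{q,q}$. Under that measure $(Z_L)$ is stationary, with some mean $\mu_R$, and it is ergodic by (E). Thus under $J_{p,q}$,
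\[
\lim_{\ell\to\infty}\lim_{L\to\infty}\Big\|\frac1\ell\int_L^{L+\ell}Z_y\,dy-\mu_R\Big\|_2=0 .
\]
Cutting $[0,N]$ into blocks of length $\ell$ shows that $\frac1N\int_0^NZ_L\,dL\to\mu_R$ in $L^2$. Finally, $\mu_R$ is the mean of $\chi(h(0))$ for an input through $(0,0)$ with drift $0$ on $[0,R]$ and $2q$ elsewhere. By $(*)$ it tends to $\ee\chi(\xi)$ as $R\to\infty$. This proves \eqref{eq:claim}.

By exchange, \eqref{eq:claim} also holds for $\hJ^L$ and $\hJ_{p,q}$, with another finite random variable $\hat\xi$. The laws of $\xi$ and $\hat\xi$ depend only on $q$. Now \eqref{eq:JL} gives
\[
J_{p,q}(E)\,\ee\big[e^{q\xi}\chi(\xi)\big]=\lambda\,\hJ_{p,q}(E)\,\ee\chi(\hat\xi).
\]
Choose $\chi\ge0$ so that both expectations are positive, and let $\lambda_+(q)=\ee\chi(\hat\xi)/\ee[e^{q\xi}\chi(\xi)]$. For fixed $m$, the events $E$ form a generating $\pi$-system on $\{-m\le f(0)<m,\ -m<g(0)\le m\}$. This set is one of them, and has finite measure. Letting $m\to\infty$ and using Lem.~\ref{lem:loc}(c) finishes the proof.
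\end{proof}

\subsection{Proof of Thm.~\ref{thm:int}}

Starting from (R), apply Lem.~\ref{lem:tilt} and then its reflection. We get $J_{p,q}=\lambda_-(p)\lambda_+(q)\hJ_{p,q}$. By (H), $f(0)$ is distributed according to Lebesgue measure under both $J_{p,p}$ and $\hJ_{p,p}$. Hence $\lambda_-(p)\lambda_+(p)=1$. Setting $\Theta=-\log\lambda_+$, we have $\Theta(0)=0$ and
\begin{equation}\label{eq:rev}
W_{p,q}(dg)\,\hP(g;df)=e^{\Theta(q)-\Theta(p)}\,W_{p,q}(df)\,\sP(f;dg).
\end{equation}

Fix $\varphi\in\UC_c$ and integrate \eqref{eq:rev} over $\{f\ge\varphi\}$. By (D) the left hand side becomes $W_{p,q}(dg)\sP(\varphi;h\le g)=(\sP\Lambda_{p,q})(\varphi;dg)$. The right hand side becomes $e^{\Theta(q)-\Theta(p)}(\Lambda_{p,q}\sP)(\varphi;dg)$. This is \eqref{eq:comm}. Integrating instead over $\{f\not\ge\varphi\}$ and over all $g$ gives \eqref{eq:wick} for $n=1$ and $p<q$.

For the remaining cases we may assume, by antisymmetry, that $p_1>\dots>p_n>q_n>\dots>q_1$. Let
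\[
\Phi(f)=(\Lambda_{p_1,q_1}\dotsm\Lambda_{p_n,q_n}1)(f)=\Big(\bigotimes_iW_{p_i,q_i}\Big)(f\le B_1\le\dots\le B_n).
\]
Since $\sP1=1$, $n$ applications of \eqref{eq:comm} give $\sP\Phi=e^{\sum_i(\Theta(q_i)-\Theta(p_i))}\Phi$. It remains to see that $\Phi$ is a determinant.

Take $L$ so large that $f$ is finite somewhere in $[-L,L]$. Integrate the Karlin--McGregor formula \cite{KM}, for Brownian motion killed below $f$, against the boundary weights in \eqref{eq:W}. This gives
\begin{multline*}
\det\big[W_{p_i,q_j}(B\ge f\text{ on }[-L,L])\big]\\
=\sum_{\sigma}\operatorname{sgn}(\sigma)\Big(\bigotimes_iW_{p_i,q_{\sigma(i)}}\Big)\big(\text{on $[-L,L]$ the paths are disjoint and lie above }f\big),
\end{multline*}
where the sum is over permutations. All terms are finite because $p_i>q_j$, so we can let $L\to\infty$. Paths which never meet are in the same order at $-\infty$ and at $+\infty$, and these orders are dictated by the drifts. So only the identity permutation survives, and $\Phi(f)=(-1)^n\det[S_f(p_i,q_j)]$.\qed

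\section{The dispersion relation}\label{sec:cubic}

From now on $c=\infty$. We write $G_f(p,q)=(q-p)S_f(p,q)$, which is nonnegative for real $p\ne q$. Considering only the paths with $B(x)<f(x)$, we see that
\begin{equation}\label{eq:Glow}
G_f(p,q)\ge\sup_xe^{(q-p)(f(x)-(q+p)x)}\qquad\text{for }p<q .
\end{equation}

\subsection{Analytic continuation}

Let $\omega$ be a two sided Brownian motion with $\omega(0)=0$, and let $M_L=\sup_{|x|\le L}(f(x)-\omega(x))$. If $f$ is supported in $[-L,L]$, then integrating out $B(0)$ in \eqref{eq:W} gives, in both cases of \eqref{eq:S},
\begin{equation}\label{eq:G}
G_f(p,q)=\ee\exp\big\{q\omega(L)-p\omega(-L)-(p^2+q^2)L+(q-p)M_L\big\}.
\end{equation}
This is entire, and it is bounded by $C_fe^{C_f\rho^2}$ for $|p|,|q|\le\rho$. For general $f$ and $\rho\ge1$ put
\[
Y_\rho(f)=\max\Big\{\sup_x\big(f(x)+100\rho|x|\big),\,-\sup_xf(x)\Big\}\in[0,\infty].
\]

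\begin{lem}\label{lem:G}
There is a universal constant $C$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Suppose that $Y_\rho(f)<\infty$ for every $\rho$. Then $G_f$ extends to an entire function, which is the pointwise limit of $G_{f|_{[-L,L]}}$. For $|p|,|q|\le\rho$ we have $|G_f(p,q)|\le Ce^{36\rho Y_\rho(f)}$. The same bound holds for $G_{f|_{[-L,L]}}$ once $[-L,L]$ contains a maximizer of $f$.
\item For all $f\in\UC$ and $a\ge1$,
\[
e^{aY_a(f)}\le C\big(1+G_f(2a,-2a)+G_f(\tfrac{99}2a,\tfrac{101}2a)+G_f(-\tfrac{101}2a,-\tfrac{99}2a)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Replacing $f$ by $\rho f(\cdot/\rho^2)$ and using Brownian scaling, we may take $\rho=1$. Write $Y=Y_1(f)$ and $G_L=G_{f|_{[-L,L]}}$. The maximum of $f$ is at least $-Y$, and it is attained in $[-Y,Y]$. Let $L\ge Y+1$ and $\omega^*=\sup_{|x|\le L+1}|\omega(x)|$. Express both $G_L$ and $G_{L+1}$ by \eqref{eq:G} on $[-L-1,L+1]$. Since $|M_L|,|M_{L+1}|\le Y+\omega^*$, both integrands are bounded by $e^{2Y+2(L+1)+4\omega^*}$, which has $L^2$ norm at most $3e^{2Y+34(L+1)}$.

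The two integrands differ only if $M_{L+1}\ne M_L$. This requires $Y-100L+\omega^*\ge-Y-\omega^*$, hence $\omega^*\ge49L$, an event of probability at most $4e^{-300L}$. By Cauchy--Schwarz,
\[
|G_{L+1}-G_L|\le Ce^{2Y-116L},\qquad\text{while}\qquad|G_{Y+1}|\le Ce^{36Y}.
\]
So $G_L$ converges uniformly along $L\in Y+\mathbb N$, with the stated bound. For real $p\neq q$ the limit is $G_f$ by continuity of measure. A truncation which keeps a maximizer does not increase $Y_\rho$, so the bound applies to it too. Convergence along all $L$ then follows from Vitali's theorem.

(b) Let $U=\sup_x(f(x)+100a|x|)$ and $m=\sup f$. By \eqref{eq:Glow}, $e^{aU}$ is at most the sum of the last two terms, so we may assume $U<\infty$. Averaging the bounds $f\le m$ and $f\le U-100a|\cdot|$ gives $f\le0.9m+0.1U-10a|\cdot|$. Therefore
\[
G_f(2a,-2a)\ge c_0\,e^{-4a(0.9m+0.1U)},
\]
where $c_0=G_{-10a|\cdot|}(2a,-2a)$ is positive and, by scaling, independent of $a$. Taking square roots, $e^{-1.8am}\le C(G_f(2a,-2a)+e^{0.4aU})$. This bounds $e^{-am}$ as required.
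\end{proof}

Let $\sP$ be a symmetric kernel on $\UC$ and let $f$ be compactly supported. Lem.~\ref{lem:G}(b) and the case $n=1$ of \eqref{eq:wick} show that $\ee_fe^{aY_a(h)}<\infty$ for every $a\ge1$. As $Y_\rho$ increases with $\rho$, Lem.~\ref{lem:G}(a) shows that $G_h$ is almost surely entire, and that
\begin{equation}\label{eq:prod}
\ee_f\sup_{|p|,|q|\le\rho}|G_h(p,q)|^n\le C^n\,\ee_fe^{aY_a(h)}<\infty,\qquad a=36n\rho .
\end{equation}
If $f$ is the narrow wedge at the origin, then $\ee_fG_h(0,z)$ and $\ee_fG_h(z,0)$ are entire, and on $\rr$ they equal $e^{\Theta(z)}$ and $e^{-\Theta(z)}$. Their product is $1$, so $\Theta$ extends to an entire function.

After multiplication by $\prod_{i,j}(q_j-p_i)$, both sides of \eqref{eq:wick} are now entire, and they agree on an open subset of $\rr^{2n}$. This proves the second assertion of Thm.~\ref{thm:cubic}. The same argument applies to the iterates $\sP^N$, which satisfy \eqref{eq:wick} with $N\Theta$ in place of $\Theta$.

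\subsection{An inequality from positivity}

\begin{lem}\label{lem:ineq}
For all $\alpha\in\rr$ and $s>0$,
\begin{equation}\label{eq:ineq}
\Re\Theta(\alpha+\I\sqrt2\,s)\le2\Theta(\alpha-s)-\Theta(\alpha-2s).
\end{equation}
The same inequality holds for $\widetilde\Theta(z)=-\Theta(-z)$.
\end{lem}

\begin{proof}
Let $p=\alpha-s$ and $q=\alpha+\I\sqrt2s$. First let $h$ be deterministic and compactly supported. For $j\in\mathbb Z$ put $m_j=\sup_{[j,j+1]}h$, and let $E_j$ be the event that $B\ge h$ on $(-\infty,j]$ but not on $[j,j+1]$. By \eqref{eq:W} and analytic continuation in the second variable,
\[
S_h(p,q)=\sum_j\int_{E_j}e^{(q-\alpha)B(j+1)-(q^2-\alpha^2)(j+1)}\,dW_{p,\alpha}.
\]
The integrand has modulus $e^{2s^2(j+1)}$. By translation,
\[
W_{p,\alpha}(E_j)\le W_{p,\alpha}\big(\textstyle\inf_{[j,j+1]}B<m_j\big)=Ce^{sm_j-(\alpha^2-p^2)j}.
\]
In the other direction, for any real $s'$,
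\[
S_h(p-s',\alpha-s')\ge W_{p-s',\alpha-s'}\big(\textstyle\sup_{[j,j+1]}B<m_j\big)=C'e^{sm_j-(\alpha^2-p^2)j+2ss'j}.
\]
Here $C,C'\in(0,\infty)$ do not depend on $h$ or $j$. So the $j$th term is at most a constant times $e^{2s(s-s')j}S_h(p-s',\alpha-s')$. Take $s'=s+\ep$ for $j\ge0$ and $s'=s-\ep$ for $j<0$, and sum:
\[
|S_h(p,q)|\le C_{\alpha,s,\ep}\sum_\pm S_h(\alpha-2s\pm\ep,\alpha-s\pm\ep).
\]
By Lem.~\ref{lem:G}(a) this extends to any $h$ for which all the $Y_\rho(h)$ are finite.

Apply it to the output of $\sP^N$ started from the narrow wedge, and take expectations:
\[
e^{N(\Re\Theta(q)-\Theta(\alpha-s))}\le C'_{\alpha,s,\ep}\sum_\pm e^{N(\Theta(\alpha-s\pm\ep)-\Theta(\alpha-2s\pm\ep))}.
\]
Letting $N\to\infty$ and then $\ep\to0$ gives \eqref{eq:ineq}. Finally $S_{h(-\cdot)}(p,q)=S_h(-q,-p)$, so $\widetilde\Theta$ is the dispersion relation of the reflected kernel.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:cubic}}

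What remains is a statement about entire functions. It is an analogue of Marcinkiewicz's theorem \cite{Mar} that a polynomial cumulant generating function has degree at most two.

\begin{lem}
Let $\Theta$ be entire and real on $\rr$. If $\Theta$ and $\widetilde\Theta$ satisfy \eqref{eq:ineq}, then $\Theta$ is a polynomial of degree at most three, and $\Theta'''\ge0$.
\end{lem}

\begin{proof}
The right hand side of \eqref{eq:ineq} minus the left is $s^3\Theta'''(\alpha)+O(s^4)$, so $\Theta'''\ge0$ on $\rr$. Real quadratics satisfy \eqref{eq:ineq} with equality. We may therefore assume that $\Theta(0)=\Theta'(0)=\Theta''(0)=0$ and $\Theta\not\equiv0$. Then $\Theta$ is positive and increasing on $(0,\infty)$.

\smallskip
\emph{Step 1: $\Theta$ is a polynomial.} Let $\eta=\Theta'/\Theta$. We show that $\alpha\eta(\alpha)$ is bounded on $[1,\infty)$, using Zalcman's rescaling \cite{Zal}. Suppose that $a_n\eta(a_n)\to\infty$. Let $\alpha_n$ maximize $(a_n/2-|\alpha-a_n|)\eta(\alpha)$ over $|\alpha-a_n|\le a_n/2$. Put $d_n=a_n/2-|\alpha_n-a_n|$ and $\eta_n=\eta(\alpha_n)$. Then $\alpha_n\eta_n\ge d_n\eta_n\to\infty$, and $\eta\le2\eta_n$ within distance $d_n/2$ of $\alpha_n$. The functions
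\[
\psi_n(z)=\Theta(\alpha_n+z/\eta_n)/\Theta(\alpha_n)
\]
satisfy $\psi_n(0)=\psi_n'(0)=1$, and $0<\psi_n(x)\le e^{2x_+}$ for real $|x|\le d_n\eta_n/2$. On any compact set and for large $n$, the last term of \eqref{eq:ineq} can be dropped by positivity, which leaves
\begin{equation}\label{eq:psi}
\Re\psi_n(x+\I y)\le2\exp\big\{2(x-|y|/\sqrt2)_+\big\}.
\end{equation}
By the Borel--Carath\'eodory inequality, a subsequence converges to an entire function $\psi$ of exponential type which satisfies \eqref{eq:psi}.

In particular $\Re\psi\le2$ in the two half planes $x<\pm y/\sqrt2$. A holomorphic function with real part bounded above in a half plane grows at most linearly along interior rays. So $|\psi(z)|\le C(1+|z|)$ on the rays $\arg z=\pm\pi/3$ and $\arg z=\pi$. These cut the plane into sectors of opening less than $\pi$, and by Phragm\'en--Lindel\"of the bound holds everywhere. Thus $\psi(z)=1+z$, which contradicts $\psi\ge0$ on $\rr$.

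Hence $\Theta$ grows at most polynomially on $[0,\infty)$. Applying this to $\widetilde\Theta$ gives the same on $(-\infty,0]$. Now \eqref{eq:ineq} bounds $\Re\Theta$ above by a polynomial in $|z|$, so $\Theta$ is a polynomial.

\smallskip
\emph{Step 2: the degree.} Suppose that the degree is $d\ge4$. Since $\Theta'''\ge0$, $d$ is odd and the leading coefficient is positive. By scaling, $z^d$ itself satisfies \eqref{eq:ineq}, so
\[
\Re(\alpha+\I\sqrt2)^d\le2(\alpha-1)^d-(\alpha-2)^d\qquad\text{for all }\alpha\in\rr .
\]
For $d=5$ the right hand side minus the left equals $30(2\alpha-1)(\alpha-1)$, which is negative at $\alpha=\frac34$. For $d\ge7$ choose $\alpha$ with $\arg(\alpha+\I\sqrt2)=2\pi/d$. Then $\alpha>1$, because $2\pi/7<\arctan\sqrt2$. The left hand side is $(\alpha^2+2)^{d/2}$. The right hand side is at most $3$ if $\alpha<2$, and at most $\alpha^d$, by convexity, if $\alpha\ge2$. In every case we have a contradiction.
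\end{proof}

\section{Derivation of KP}\label{sec:kp}

We now prove the ``only if'' part of Thm.~\ref{thm:kpz}. Formally it follows by averaging a Fredholm series term by term using \eqref{eq:wick}. Our bounds only justify this for finitely many terms and a short time. We therefore replace the dynamics one short step at a time, as in Lindeberg's method; see \cite{DZ} for a different use of that method in this context.

\subsection{The Fredholm series}

Fix $x_1<\dots<x_m$ and $r_1,\dots,r_m$, and let
\[
F_s(f)=\pp\big(\fh(s,x_i;f)\le r_i,\ i=1,\dots,m\big).
\]
We recall the formula for $F_s$ from \cite[Sec.~4]{MQR}, in the form given in \cite[Sec.~1.1]{QR}. Let $\Gamma$ consist of the rays $1+e^{\pm\I\pi/3}[0,\infty)$, oriented upwards. For a Brownian motion $B$ started at $z$, let $\tau_\pm=\inf\{y\ge0:B(y)\le f(\pm y)\}$. Put
\[
\fS_{s,x}(z)=\frac1{2\pi\I}\int_\Gamma e^{sw^3/3+xw^2+zw}\,dw,\qquad
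\fS^\pm_{s,x}(z,v)=\ee\big[\fS_{s,x-\tau_\pm}(B(\tau_\pm)-v)\,\uno{\tau_\pm<\infty}\big],
\]
and
\begin{multline}\label{eq:H}
\fH^{s,f}_{ij}(u,v)=\int_\rr\Big[\fS^-_{s,-x_i}(z,u)\,\fS_{s,x_j}(z-v)+\fS_{s,-x_i}(z-u)\,\fS^+_{s,x_j}(z,v)\\
-\fS^-_{s,-x_i}(z,u)\,\fS^+_{s,x_j}(z,v)\Big]dz .
\end{multline}
Then $F_s(f)$ is the Fredholm determinant $\det(\mathbf I-\fK)$ on $\bigoplus_iL^2(r_i,\infty)$, where
\[
\fK_{ij}=-e^{(x_j-x_i)\p^2}\uno{i<j}+\fH^{s,f}_{ij}.
\]
We write its Fredholm series as $F_s(f)=\sum_{n\ge0}T_n(s,f)$. Thus $T_n$ is $(-1)^n/n!$ times the integral of the $n\times n$ principal minors of $\fK$. The next two lemmas are proved in Appx.~\ref{app}.

\begin{lem}\label{lem:T}
Given $0<s_0<s_1$ there is $C$ such that, for $s\in[s_0,s_1]$, $M\ge0$ and $f\le M$,
\[
|T_n(s,f)|\le b(M)^n/\sqrt{n!},\qquad b(M)=e^{C(1+M^{3/2})}.
\]
The bound remains true with absolute values inside the integral defining $T_n$.
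\end{lem}

\begin{lem}\label{lem:contour}
Suppose that $f$ is compactly supported. Then
\begin{equation}\label{eq:contour}
\fH^{s,f}_{ij}(u,v)=\frac1{(2\pi\I)^2}\int_\Gamma\int_\Gamma e^{sw^3/3-x_iw^2-uw}\,e^{sq^3/3+x_jq^2-vq}\,S_f(-w,q)\,dw\,dq .
\end{equation}
The formula also holds for any $f\in\UC$ such that the integral converges absolutely when $S_f(-w,q)$ is replaced by $e^{36\rho Y_\rho(f)}$, with $\rho=|w|\vee|q|$.
\end{lem}

\subsection{A short step}

\begin{prop}\label{prop:step}
Given $0<s_0<s_1$ and $R\ge0$ there is $C$ with the following property. Let $\sP$ be a symmetric kernel on $\UC$ with $\Theta(z)=\tau z^3/3$, and let $\delta\in(0,1]$ satisfy $\delta\ge\tau$. Then
\[
|\ee_fF_s(h)-F_{s+\tau}(f)|\le C\delta^2
\]
for all $s\in[s_0,s_1]$ and all $f\in\UC$ with $f\le R-|\cdot|$.
\end{prop}

\begin{proof}
We may assume that $\delta$ is small. Put $N=\lfloor\delta^{-1/4}\rfloor$, and suppose first that $f$ is compactly supported.

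We begin with the tail of $\sup h$. For $a>0$ we have $G_f(-a,a)\le G_{R-|\cdot|}(-a,a)=e^{2aR}\,\ee e^{2a(e_1\vee e_2)}$, where $e_1,e_2$ are exponential with rate $2a+1$. So \eqref{eq:Glow} and \eqref{eq:wick} give
\[
\ee_fe^{2a(\sup h-R)}\le2(2a+1)e^{2\delta a^3/3}.
\]
Choosing $a=\sqrt{y/\delta}$,
\begin{equation}\label{eq:tail}
\sP(f;\sup h>R+y)\le Ce^{-y^{3/2}/\sqrt\delta},\qquad y\ge1 .
\end{equation}

Next we claim that
\begin{equation}\label{eq:Tn}
\ee_fT_n(s,h)=T_n(s+\tau,f)\qquad\text{for }n\le N .
\end{equation}
By Lem.~\ref{lem:G}(b), \eqref{eq:wick} and \eqref{eq:G}, the left hand side of \eqref{eq:prod} is at most
\[
C_{f,n}\exp\{C_{f,n}\rho^2+C_0\delta n^3\rho^3\},
\]
where $C_0$ is universal. On $\Gamma$ we have $|w+q|\ge2$, and the exponentials in \eqref{eq:contour} decay like $e^{-s|w|^3/3+O(|w|^2)}$ and $e^{-s|q|^3/3+O(|q|^2)}$. For small $\delta$ we have $C_0\delta N^3<s_0/3$. Hence \eqref{eq:contour} applies almost surely to $h$.

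By multilinearity, a minor of $\fH^{s,h}$ of order $l\le N$ is then a $2l$-fold contour integral of $\det[S_h(-w_i,q_j)]_{i,j=1}^l$. The same bound allows us to take the expectation inside. By Thm.~\ref{thm:cubic}, doing so replaces $S_h(-w,q)$ by $e^{\tau(w^3+q^3)/3}S_f(-w,q)$. So the mean of the minor is the corresponding minor of $\fH^{s+\tau,f}$. A minor of $\fK$ is a linear combination of minors of $\fH$, with coefficients depending only on the heat kernels. Finally, \eqref{eq:tail} gives $\ee_fb((\sup h)_+)^N<\infty$, so by Lem.~\ref{lem:T} we may also exchange the expectation with the integral defining $T_n$. This proves \eqref{eq:Tn}. Note that the constants $C_{f,n}$ were used only to justify these exchanges.

We now split according to whether $\sup h\le R+1$, and use $0\le F_s\le1$:
\[
|\ee_fF_s(h)-F_{s+\tau}(f)|\le2\sum_{n>N}\frac{b(R+1)^n}{\sqrt{n!}}+(N+2)\,\ee_f\big[b(\sup h)^N\,\uno{\sup h>R+1}\big].
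\]
For $y\ge1$ we have $b(R+y)^N\le e^{C_RNy^{3/2}}$, and $N\ll\delta^{-1/2}$. So by \eqref{eq:tail} both terms decay faster than any power of $\delta$, uniformly in $f$.

It remains to remove the assumption on the support. By (D),
\begin{equation}\label{eq:trunc}
\sP(f|_{[-L,L]};h\le g)\longrightarrow\sP(f;h\le g)\qquad\text{as }L\to\infty,
\end{equation}
for all $f\in\UC$ and $g\in-\UC$. The same holds for $\sK_{s+\tau}$. Let $\mathfrak d$ equal $-r_i$ at $x_i$ and $-\infty$ elsewhere. By skew time reversibility, $\ee_fF_s(h)$ is the average of $\sP(f;h\le g)$ over an independent $g=-\fh(s,\cdot\,;\mathfrak d)$. So the estimate passes from $f|_{[-L,L]}$ to $f$.
\end{proof}

\subsection{Proof of Thm.~\ref{thm:kpz}}

Let $(\sP_t)$ be a semigroup of symmetric kernels on $\UC$. By Thm.~\ref{thm:cubic}, the dispersion relations are $\frac13\kappa(t)z^3-x(t)z^2+r(t)z$, and by \eqref{eq:wick} they are additive in $t$. Since $\kappa(t)\ge0$, it follows that $\kappa(t)=\kappa t$. After composing $\sP_t$ with translation by $(-x(t),-r(t))$, we may assume that its dispersion relation is $\kappa tz^3/3$.

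Fix $s,t>0$ and a compactly supported $f$. Let $h_0=f,h_1,\dots,h_n$ be the Markov chain with kernel $\sP_{t/n}$, and put
\[
X_j=F_{s+\kappa t(1-j/n)}(h_j),\qquad\sigma=\min\{j:h_j\not\le R-|\cdot|\}.
\]
By Prop.~\ref{prop:step}, on $\{\sigma>j\}$ the conditional mean of $X_{j+1}-X_j$ is at most $C_Rn^{-2}$ in absolute value. By \eqref{eq:wick},
\[
e^{-\kappa tj/(3n)}\big(G_{h_j}(-1,0)+G_{h_j}(0,1)\big)
\]
is a nonnegative martingale with finite mean. By \eqref{eq:Glow} it is at least $e^{R-\kappa t/3}$ at time $\sigma$, if $\sigma\le n$. Hence $\pp(\sigma\le n)\le Ce^{-R}$, with $C$ independent of $n$ and $R$. As $0\le X_j\le1$, we obtain
\[
|\ee X_n-X_0|\le C_R/n+Ce^{-R}.
\]
The left hand side does not depend on $n$ or $R$, so it vanishes.

The $x_i$ and $r_i$ were arbitrary. Therefore $(\sP_t\sK_s)(f;\cdot)$ and $(\sK_{\kappa t}\sK_s)(f;\cdot)$ have the same finite dimensional distributions. Both are carried by continuous functions, so they are equal. As $s\to0$, the KPZ fixed point converges to its initial data in the local Hausdorff topology of $\UC$ \cite{MQR}, whose Borel $\sigma$-field is the one we use. This gives $\sP_t(f;\cdot)=\sK_{\kappa t}(f;\cdot)$ for compactly supported $f$, and \eqref{eq:trunc} extends the identity to all of $\UC$. The converse was proved in Ex.~\ref{ex:kpz}.\qed

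\appendix

\section{Estimates for the hitting kernel}\label{app}

\begin{proof}[Proof of Lem.~\ref{lem:T}]
If $\sigma>0$ and $s\sigma+y\ge1$, moving $\Gamma$ to the line $\Re w=\sigma$ gives
\begin{equation}\label{eq:airy}
|\fS_{s,y}(z)|\le Ce^{s\sigma^3/3+y\sigma^2+z\sigma}.
\end{equation}
Let $|x|\le\max_i|x_i|$ and $v\ge\min_ir_i$. Fix $\ell\ge2m+1$ such that $s_0\ell\ge1+\max_i|x_i|$. Then $|\fS_{s,x}(z-v)|\le Ce^{\ell(z-v)}$.

For $\tau\ge0$ and $z\le M$, apply \eqref{eq:airy} with $y=x-\tau$ and $\sigma=\sigma_0+2\tau/s$, where $\sigma_0=\ell+1$. The exponent in the bound for $\fS_{s,x-\tau}(z-v)$ is at most
\[
-\frac{4\tau^3}{3s^2}+C(1+\tau^2+\tau M)+\sigma_0(z-v)\le C(1+M^{3/2})+\sigma_0(z-v)-\sigma_0^2\tau .
\]
We use this at $z=B(\tau_\pm)\le M$. Both $e^{\sigma_0B(y)-\sigma_0^2y}$ and $e^{-\sigma_0B(y)-\sigma_0^2y}$ are martingales, and $e^{\sigma_0B(\tau_\pm)}\le e^{2\sigma_0M-\sigma_0B(\tau_\pm)}$. Optional stopping for each of them gives
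\[
\ee\big[|\fS_{s,x-\tau_\pm}(B(\tau_\pm)-v)|\,\uno{\tau_\pm<\infty}\big]\le e^{C(1+M^{3/2})}e^{-\sigma_0|B(0)|-\sigma_0v}.
\]
Hence \eqref{eq:H} converges absolutely, and $|\fH^{s,f}_{ij}(u,v)|\le e^{C(1+M^{3/2})}e^{-\ell(u+v)}$.

Multiply $\fK_{ij}(u,v)$ by $e^{2iu-2jv}$, where $i,j$ are the matrix indices. This does not change the principal minors. Since $2iu-2jv=(i+j)(u-v)-(j-i)(u+v)$, the heat kernel terms are now at most $Ce^{-u-v}$. So every entry is at most $e^{C(1+M^{3/2})}e^{-u-v}$. The lemma follows from Hadamard's inequality and $n^{n/2}\le e^{n/2}\sqrt{n!}$.
\end{proof}

\begin{proof}[Proof of Lem.~\ref{lem:contour}]
Let $f$ be supported in $[-L,L]$. For $B$ started at $z$, put
\[
\beta^\pm_q(z)=\ee\big[e^{qB(\tau_\pm)-q^2\tau_\pm}\uno{\tau_\pm<\infty}\big].
\]
Under $W_{-w,q}$, with $w,q>0$, the two halves of the path are independent given $B(0)=z$. By Girsanov's theorem they hit the hypograph of $f$ with probabilities $e^{-wz}\beta^-_w(z)$ and $e^{-qz}\beta^+_q(z)$. The paths which touch $f$ without going below it form a null set, since $B(0)$ has a density. Inclusion-exclusion therefore gives
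\[
S_f(-w,q)=\int_\rr\big[\beta^-_w(z)e^{qz}+e^{wz}\beta^+_q(z)-\beta^-_w(z)\beta^+_q(z)\big]dz .
\]
This extends analytically to $\Re w,\Re q>0$. Since $\tau_\pm\le L$ whenever it is finite, on $\Gamma\times\Gamma$ the integral and the expectations converge absolutely, with bound $C_fe^{C_f(|w|^2+|q|^2)}$. We may thus integrate against the exponentials in \eqref{eq:contour} and use Fubini's theorem, which yields \eqref{eq:H}.

For the second assertion, apply the first to $f|_{[-L,L]}$ and let $L\to\infty$. The right hand side converges by Lem.~\ref{lem:G}(a) and dominated convergence. On the left hand side, truncation only inserts the indicators of $\{\tau_\pm\le L\}$. Since $f$ is bounded above, it converges by the bounds in the previous proof.
\end{proof}

\begin{thebibliography}{GKRV09}

\bibitem[AH23]{AH} A.~Aggarwal and J.~Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.

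\bibitem[AOW19]{AOW} T.~Assiotis, N.~O'Connell and J.~Warren. Interlacing diffusions. \emph{S\'eminaire de Probabilit\'es L}, Springer, 2019.

\bibitem[BS02]{BS} V.~Belitsky and G.~M.~Sch\"utz. Diffusion and scattering of shocks in the partially asymmetric simple exclusion process. \emph{Electron. J. Probab.} 7 (2002).

\bibitem[BSS24]{BSS} O.~Busani, T.~Sepp\"al\"ainen and E.~Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.} 52 (2024).

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem[DZ24]{DZ} D.~Dauvergne and L.~Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.

\bibitem[GKRV09]{GKRV} C.~Giardin\`a, J.~Kurchan, F.~Redig and K.~Vafayi. Duality and hidden symmetries in interacting particle systems. \emph{J. Stat. Phys.} 135 (2009).

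\bibitem[GGP26]{GGP} L.~Gr\"afner, M.~Gubinelli and N.~Perkowski. The infinitesimal generator of the KPZ fixed point. arXiv:2612.39570.

\bibitem[KM59]{KM} S.~Karlin and J.~McGregor. Coincidence probabilities. \emph{Pacific J. Math.} 9 (1959).

\bibitem[Mar39]{Mar} J.~Marcinkiewicz. Sur une propri\'et\'e de la loi de Gauss. \emph{Math. Z.} 44 (1939).

\bibitem[MQR21]{MQR} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227 (2021), 115--203.

\bibitem[MQR22]{MQR2} K.~Matetski, J.~Quastel and D.~Remenik. Polynuclear growth and the Toda lattice. arXiv:2209.02643.

\bibitem[MJD00]{MJD} T.~Miwa, M.~Jimbo and E.~Date. \emph{Solitons: Differential Equations, Symmetries and Infinite Dimensional Algebras}. Cambridge University Press, 2000.

\bibitem[NQR20]{NQR} M.~Nica, J.~Quastel and D.~Remenik. One-sided reflected Brownian motions and the KPZ fixed point. \emph{Forum Math. Sigma} 8 (2020).

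\bibitem[OY01]{OY} N.~O'Connell and M.~Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96 (2001).

\bibitem[QR22]{QR} J.~Quastel and D.~Remenik. KP governs random growth off a one dimensional substrate. \emph{Forum Math. Pi} 10 (2022). arXiv:1908.10353.

\bibitem[QRo26]{QRo} J.~Quastel and C.~A.~Rodriguez. Airy path integral representation for the Kadomtsev--Petviashvili equation. arXiv:2611.31500.

\bibitem[Rod26]{Rod} C.~A.~Rodriguez. Non-abelian Hirota--Miwa equations for the KPZ universality class. arXiv:2608.02772.

\bibitem[Sie76]{Sie} D.~Siegmund. The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes. \emph{Ann. Probab.} 4 (1976).

\bibitem[Vir20]{Vir} B.~Vir\'ag. The heat and the landscape I. arXiv:2008.07241.

\bibitem[War07]{War} J.~Warren. Dyson's Brownian motions, intertwining and interlacing. \emph{Electron. J. Probab.} 12 (2007).

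\bibitem[Zal75]{Zal} L.~Zalcman. A heuristic principle in complex function theory. \emph{Amer. Math. Monthly} 82 (1975).

\end{thebibliography}

\end{document}
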